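\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\df}{\overset{\mathrm{def}}{=}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bfseries Riesz transforms and Meyer's inequalities\\ for exclusion and interchange processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
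\maketitle

\begin{abstract}
We prove Meyer's inequalities $\norm{\nabla f}_p \approx \norm{A^{1/2}f}_p$, $2\leq p<\infty$, for the nearest neighbour interchange process on $(\Z/N\Z)^d$, with constants depending only on $p$ and $d$. They pass to the symmetric simple exclusion process, with any number of particles and species, and to the lattice $\Z^d$. For constant jump rates and periodic boundary conditions, this answers Funaki's question on a size independent Littlewood-Paley-Stein inequality for Kawasaki dynamics. We also give the substitute for $1<p<2$, where the equivalence is false, and we treat configuration dependent rates when $p$ is close to $2$ or the rates are close to constant. The proof rests on an intertwining relation between the gradient and the semigroup which holds up to an error with a power saving. The error is estimated in $L^2$ by a Bochner identity, and the estimate is carried to $L^p$ by an entropy argument.
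\end{abstract}

\tableofcontents

\section{Introduction}

Stein \cite{Ste2} discovered that the equivalence $\norm{\nabla f}_p\approx\norm{(-\Delta)^{1/2}f}_p$ on $\R^n$ holds with constants which do not depend on $n$. Meyer \cite{Mey2} proved the analogous statement for the Ornstein-Uhlenbeck semigroup (see also \cite{Pis}). For a general symmetric Markov semigroup $T_t=\e^{-tA}$, with $|\nabla f|^2$ its carr\'e du champ, Meyer's problem asks whether
\begin{equation}
\label{Meyer}
\norm{\nabla f}_p\approx_p\norm{A^{\frac12}f}_p .
\end{equation}
The answer is positive for diffusions with nonnegative curvature, by a theorem of Bakry \cite{Bak}. For $p\geq2$, it is positive on discrete cubes and products of abelian groups by the work of Lust-Piquard \cite{Lus1}, \cite{Lus2} (see \cite{DIPV} for a recent proof), and for semigroups of Fourier multipliers by the work of Junge, Mei and Parcet \cite{JMP}. In all these situations the gradient intertwines the semigroup with a contractive semigroup on vector fields. For multipliers the relation takes the form $\partial T_t=(\mathrm{Id}\otimes T_t)\partial$, or a crossed product version of it, see \cite{ArK}.

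The two halves of \eqref{Meyer} are now known to be of different natures. The obstacle method of Ouyang, Spector and Stockdale \cite{OSS} bounds the Riesz transform $\nabla A^{-1/2}$ for $p\leq 2$ on all complete manifolds \cite{CJLL}, and it has a version on graphs \cite{Wan}. By duality, it gives the inequality $\gtrsim$ in \eqref{Meyer} for $p\geq2$. The inequality $\lesssim$ for $p>2$ is false in general. On manifolds, Chen, Duong, Li and Yan \cite{CDLY} have derived it, with a dimension free constant, from the pointwise estimate $|\nabla T_tf|^2\leq CT_t|\nabla f|^2$. On graphs, the results of \cite{BaR} and \cite{CCH} involve quantities such as the doubling constant, the degree or the spectral gap. For a particle system these degenerate as the volume grows.

This difficulty appears in the work of Funaki \cite{Fun}, who uses Bakry's theorem to prove a Boltzmann-Gibbs principle in $L^p$ for Ginzburg-Landau models with a convex potential. He calls \eqref{Meyer} the Littlewood-Paley-Stein inequality and stresses that its constants must be uniform in the size of the system. In \cite[Section 1]{Fun}, he raises the problem of extending it to particle systems such as Kawasaki dynamics. We solve this problem for the basic Kawasaki dynamics, the symmetric simple exclusion process, in every dimension. We are not aware of an earlier bound for its Riesz transform which is uniform in the volume and the number of particles, for any $p>2$, even if $d=1$.

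It is no harder to give each particle its own label. Let $V\df(\Z/N\Z)^d$, where $N\geq3$, and let $E$ be its set of nearest neighbour edges. Let $\Sy$ be the group of permutations of $V$, with the uniform probability. We think of $\sigma(x)$ as the label at the site $x$, and we identify an edge with the transposition of its endpoints. The \textit{interchange process} has generator $-A$, where
\begin{equation}
\label{def-A}
A\df\sum_{e\in E}\nabla_e,\qquad (\nabla_ef)(\sigma)\df f(\sigma)-f(\sigma e),\qquad |\nabla f|^2\df\sum_{e\in E}|\nabla_ef|^2 .
\end{equation}

\begin{thm}[see Theorem \ref{Th-main} and Corollary \ref{Cor-small-p}]
\label{Th-intro}
Suppose $2\leq p<\infty$. For any $N\geq3$ and any function $f$ on $\Sy$, we have
\[
\norm{\nabla f}_p\approx_{p,d}\norm{A^{\frac12}f}_p .
\]
If $1<p<2$, then $\norm{A^{1/2}f}_p\approx_{p,d}\inf\norm{(\sum_e|F_e|^2)^{1/2}}_p$, where the infimum runs over the families $(F_e)_{e\in E}$ such that $\nabla_eF_e=\nabla_ef$ for every $e$.
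\end{thm}

As on the discrete cube, \eqref{Meyer} itself fails for $p<2$, see Remark \ref{Rem-fail}. We now describe two families of particle systems which are covered.

\paragraph{Exclusion processes}
Let $\Sigma$ be a finite set of species. Formula \eqref{def-A} makes sense for functions of a configuration $\eta\in\Sigma^V$, and for local functions on $\Sigma^{\Z^d}$. The choice $\Sigma=\{0,1\}$ gives the symmetric simple exclusion process \cite{KiL}, \cite{Lig}.

\begin{thm}[see Corollary \ref{Cor-exclusion}]
Suppose $2\leq p<\infty$. The equivalence \eqref{Meyer} holds, with constants depending only on $p$ and $d$, for every permutation invariant probability measure on $\Sigma^V$ and for every homogeneous product measure on $\Sigma^{\Z^d}$.
\end{thm}

\paragraph{Dynamics with speed change}
Suppose $0<\kappa\leq1$. We call \textit{$\kappa$-elliptic rates} any family of functions $c_e\colon\Sy\to[\kappa,1]$ with $c_e(\sigma e)=c_e(\sigma)$, and we put $A_c\df\sum_ec_e\nabla_e$. No locality, translation invariance or gradient condition is required.

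\begin{thm}[see Theorem \ref{Th-speed}]
There exist $\varepsilon(d,\kappa)>0$ and $\delta(d,p)>0$ with the following property. If $2\leq p<\infty$, and if $p\leq2+\varepsilon(d,\kappa)$ or $\kappa\geq1-\delta(d,p)$, then $\norm{\nabla f}_p\approx_{p,d,\kappa}\norm{A_c^{1/2}f}_p$ for all $\kappa$-elliptic rates.
\end{thm}

The new part of Theorem \ref{Th-intro} is the bound on the Riesz transform. Transpositions along adjacent edges do not commute, and we have no exact intertwining relation at our disposal. We prove an approximate one. Let $\partial_if$ be the family of the differences along the edges $\{x,x+\ee_i\}$. Attach each of them to the \textit{label} at $x$, and let $T_t\otimes\mathrm{Id}$ act on families indexed by labels. An exchange moves one label forward and another backward, which leads to the operator $(J_i\Phi)_x\df\Phi_x-\Phi_{x+\ee_i}$. We show in Theorem \ref{Th-commutation} that
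\begin{equation}
\label{approx-intro}
\big\Vert\big(\partial_iT_t-J_i(T_t\otimes\mathrm{Id})\partial_i\big)T_t\big\Vert_{2\to2}\lesssim_d t^{-\frac12-\frac1{10}},\qquad t\geq1 .
\end{equation}
Independently, we show in Theorem \ref{Th-gradient} that each of the two terms has norm $O(\sqrt{\log(2+t)/t})$ on every $L^q$, $2\leq q<\infty$. By interpolation, a power saving survives in $L^p$, and the error can be integrated over all scales. The remaining term is handled by classical square functions.

Section \ref{Sec-prelim} fixes the notation and collects the facts which hold for all reversible chains, including the converse inequality. Section \ref{Sec-gradient} contains the $L^q$ estimate and Section \ref{Sec-commutation} the proof of \eqref{approx-intro}. These two sections are independent. In Section \ref{Sec-Meyer}, we deduce the three theorems and indicate which cases of Funaki's question are left open.

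\section{Preliminaries}
\label{Sec-prelim}

\subsection{Transpositions, fields and gradients}

Implicit constants may depend on $d$ and on the parameters written as subscripts, but never on $N$. Functions are real valued, and we complexify when we apply the Riesz-Thorin theorem. We write $|z|$ for the graph distance from $0$ to $z\in V$ and $\ee_1,\dots,\ee_d$ for the coordinate vectors. For a family $F=(F_\alpha)$ of functions on $\Sy$, we let $|F|\df(\sum_\alpha|F_\alpha|^2)^{1/2}$ and $\norm{F}_p\df\norm{\,|F|\,}_p$.

\paragraph{Representations}
The group $\Sy$ acts on functions by $(\gamma f)(\sigma)\df f(\sigma\gamma)$. We let $\nabla_{xy}\df1-(xy)$, with the convention $(xx)=1$. The elements $\nabla_{xy}$, $A$ and $T_t=\e^{-tA}$ belong to the group algebra $\R[\Sy]$, so they act in every orthogonal representation. We have
\begin{equation}
\label{rules}
\nabla_{xy}^*=\nabla_{xy},\qquad\nabla_{xy}^2=2\nabla_{xy},\qquad\nabla_{xy}\gamma=\gamma\nabla_{\gamma^{-1}x,\gamma^{-1}y}.
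\end{equation}
For a vector $h$ in such a representation, $\norm{\nabla h}_2^2\df\sum_e\norm{\nabla_eh}_2^2=2\langle Ah,h\rangle$. The spectral theorem gives
\begin{equation}
\label{spectral}
\norm{\nabla T_th}_2\leq t^{-\frac12}\norm{h}_2,\qquad\norm{A^jT_th}_2\lesssim_jt^{-j}\norm{h}_2 .
\end{equation}
If $x_0,\dots,x_n$ are distinct and $s_j=(x_{j-1}x_j)$, then $(x_0x_n)=s_1\cdots s_{n-1}s_ns_{n-1}\cdots s_1$. This yields the first of the following standard path inequalities \cite{DSC}. The second follows by summing over the translates of a geodesic:
\begin{equation}
\label{path}
\norm{\nabla_{x_0x_n}h}_2\leq2\sum_{j=1}^n\norm{\nabla_{x_{j-1}x_j}h}_2,\qquad
\Big(\sum_{x\in V}\norm{\nabla_{x,x+z}h}_2^2\Big)^{\frac12}\leq2|z|\,\norm{\nabla h}_2 .
\end{equation}
By \cite{CLR}, the spectral gap of $A$ on $L^2(\Sy)$ equals that of the random walk on $V$. In particular it is $\gtrsim N^{-2}$.

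\paragraph{Fields}
A \textit{field of order $m$} is a family $\Phi=(\Phi_\xx)_{\xx\in V^m}$ of functions on $\Sy$. Fields carry the orthogonal representation
\[
(\gamma\Phi)_\xx\df\gamma\,\Phi_{\gamma^{-1}\xx}.
\]
Expressions such as $A\Phi$, $T_t\Phi$ and $\nabla\Phi$ refer to this representation, whereas $\nabla_{yz}\Phi_\xx$ means that $\nabla_{yz}$ is applied to the function $\Phi_\xx$. Note that $(\nabla_{yz}\Phi)_\xx=\nabla_{yz}\Phi_\xx$ if neither $y$ nor $z$ is an entry of $\xx$. Unless stated otherwise, fields have order $1$. We let
\[
(\partial_if)_x\df\nabla_{x,x+\ee_i}f,\qquad(J_i\Phi)_x\df\Phi_x-\Phi_{x+\ee_i}.
\]
Thus $|\nabla f|^2=\sum_i|\partial_if|^2$ and $|J_i\Phi|\leq2|\Phi|$. Reindexing by labels, $\widetilde\Phi_a(\sigma)\df\Phi_{\sigma^{-1}a}(\sigma)$, preserves $|\Phi|$ and satisfies $\widetilde{(\gamma\Phi)}_a=\gamma\widetilde\Phi_a$. So the action of $T_t$ on fields is that of $T_t\otimes\mathrm{Id}$ on $L^p(\Sy,\ell^2_V)$. In particular $|T_t\Phi|^2\leq T_t|\Phi|^2$.

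\subsection{Square functions}

The following lemma is the usual Littlewood-Paley argument of \cite{Mey1}, \cite{Ste1}. It would bound the Riesz transform if $\partial_i$ commuted with $T_t$.

\begin{lemma}
\label{Lem-LP}
Suppose $2\leq p<\infty$. For any interval $I\subseteq(0,\infty)$, we have
\[
\Big\Vert\int_I(T_{2t}-T_{3t})\,\partial_iT_tf\,\frac{\mathrm{d}t}{\sqrt t}\Big\Vert_p\lesssim_p\norm{f}_p .
\]
\end{lemma}

\begin{proof}
Let $(\sigma_s)$ be the stationary interchange process and fix $\tau>0$. The martingale $M_s=(T_{\tau-s}f)(\sigma_s)$ has predictable bracket $\langle M\rangle_\tau=\int_0^\tau|\nabla T_{\tau-s}f|^2(\sigma_s)\dd s$. By reversibility, $\E[\langle M\rangle_\tau\,|\,\sigma_\tau]=\int_0^\tau(T_t|\nabla T_tf|^2)(\sigma_\tau)\dd t$. Since $p\geq2$, Burkholder's inequality gives $\norm{\langle M\rangle_\tau^{1/2}}_p\lesssim_p\norm{M_\tau-M_0}_p$. Letting $\tau\to\infty$, we obtain
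\[
\Big\Vert\Big(\int_0^\infty|T_t\partial_iT_tf|^2\dd t\Big)^{\frac12}\Big\Vert_p\leq\Big\Vert\Big(\int_0^\infty T_t|\nabla T_tf|^2\dd t\Big)^{\frac12}\Big\Vert_p\lesssim_p\norm{f}_p .
\]
Stein's inequality $\norm{(\int_0^\infty|tAT_tg|^2\dd t/t)^{1/2}}_r\lesssim_r\norm{g}_r$, $1<r<\infty$, holds for all symmetric Markov semigroups \cite{Ste1}, and it extends to Hilbert space valued functions. Since $T_t-T_{2t}=\int_1^2tAT_{st}\dd s$, it gives, for any field $\Phi$ and the conjugate exponent $p^*$,
\[
\Big\Vert\Big(\int_0^\infty|(T_t-T_{2t})\Phi|^2\,\frac{\mathrm{d}t}t\Big)^{\frac12}\Big\Vert_{p^*}\lesssim_p\norm{\Phi}_{p^*}.
\]
The pairing of $\Phi$ with the integral of the statement is $\int_I\langle T_t\partial_iT_tf,(T_t-T_{2t})\Phi\rangle\dd t/\sqrt t$. We conclude with the inequalities of Cauchy-Schwarz and H\"older.
\end{proof}

\subsection{The obstacle decomposition}

In this subsection, we adapt the method of \cite{OSS} to our chains. See \cite{CJLL} and \cite{Wan} for other adaptations. Fix $\kappa$-elliptic rates $c$. Then $\langle A_cf,f\rangle=\frac12\sum_e\langle c_e\nabla_ef,\nabla_ef\rangle$, so $\kappa A\leq A_c\leq A$. Negative powers are defined to be $0$ on constants. The formula
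\begin{equation}
\label{sqrt}
A_c^{\frac12}v=\frac1{2\sqrt\pi}\int_0^\infty(v-\e^{-tA_c}v)\,t^{-\frac32}\dd t
\end{equation}
shows that if $v\geq0$, then $A_c^{1/2}v\leq0$ on $\{v=0\}$.

Let $g\geq0$ and $\lambda>\norm{g}_1$. The functional $\frac12\langle A_c^{1/2}u,u\rangle-\langle g-\lambda,u\rangle$ is coercive on the cone $\{u\geq0\}$. If $u$ is a minimizer, then $\mu\df g-A_c^{1/2}u$ satisfies $\mu\leq\lambda$, with equality on $\{u>0\}$. On $\{u=0\}$ we have $\mu\geq g\geq0$. As $\mu$ and $g$ have the same mean, we obtain
\begin{equation}
\label{obstacle}
g=\mu+A_c^{\frac12}u,\qquad u\geq0,\qquad\Prob(u>0)\leq\lambda^{-1}\norm{g}_1,\qquad\norm{\mu}_2^2\leq\lambda\norm{g}_1 .
\end{equation}
We write $(\nabla h)_+$ for the family of the positive parts $(\nabla_eh)_+$.

\begin{prop}
\label{Prop-obstacle}
Suppose $1<r\leq2$.
\begin{enumerate}
\item For any $g\geq0$, we have $\norm{(\nabla A_c^{-1/2}g)_+}_r\lesssim_{r,\kappa}\norm{g}_r$.
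\item For any $g$, we have $\norm{A_c^{1/2}A^{-1/2}g}_r\lesssim_r\norm{g}_r$.
\end{enumerate}
\end{prop}

\begin{proof}
Both statements are clear for $r=2$.

1. The map $Gg\df|(\nabla A_c^{-1/2}g)_+|$ is subadditive. On $\{u=0\}$ we have $\nabla_eu\leq0$ for every $e$, hence $Gg\leq|\nabla A_c^{-1/2}\mu|$. By \eqref{obstacle} and Chebyshev's inequality, $\Prob(Gg>\lambda)\leq(1+2/\kappa)\lambda^{-1}\norm{g}_1$. This is trivially true if $\lambda\leq\norm{g}_1$. Marcinkiewicz's argument, which splits a nonnegative function into nonnegative functions, gives the result.

2. If $v\geq0$, then $A_c^{1/2}v$ has mean zero and is nonpositive on $\{v=0\}$. Hence $\norm{A_c^{1/2}v}_1\leq2\,\Prob(v\neq0)^{1/2}\norm{A_c^{1/2}v}_2$. For general $v$, we apply this to $v_\pm$ and use $\norm{\nabla v_\pm}_2\leq\norm{\nabla v}_2$ to obtain
\begin{equation}
\label{atom}
\norm{A_c^{\frac12}v}_1\leq4\,\Prob(v\neq0)^{\frac12}\norm{A^{\frac12}v}_2 .
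\end{equation}
Let $g$ be the indicator of a set of measure $m\in(0,1)$, and let $n$ be the least integer with $2^{-n}\leq m$. For $0<k<n$, let $(u_k,\mu_k)$ be given by \eqref{obstacle} for the operator $A$ and $\lambda=2^{-k}$. Put $(u_0,\mu_0)=(0,g)$ and $(u_n,\mu_n)=(A^{-1/2}g,m)$. For $0\leq k\leq n$, we have $A^{1/2}u_k=g-\mu_k$, $\Prob(u_k\neq0)\leq2^km$ and $\norm{\mu_k}_2^2\leq2^{1-k}m$. The functions $h_k\df A_c^{1/2}(u_k-u_{k-1})$ therefore satisfy $\norm{h_k}_2^2\lesssim2^{-k}m$ and, by \eqref{atom}, $\norm{h_k}_1\lesssim m$. So $\norm{h_k}_r^r\lesssim2^{-k(r-1)}m$. Summing over $k$ gives $\norm{A_c^{1/2}A^{-1/2}g}_r\lesssim_rm^{1/r}$. This is restricted type $(r,r)$ for every $1<r\leq2$, and real interpolation completes the proof.
\end{proof}

\begin{cor}
\label{Cor-div}
Suppose $2\leq p<\infty$. If a family $F=(F_e)_{e\in E}$ satisfies $eF_e=-F_e$ for every $e$, then
\begin{equation}
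\label{div}
\Big\Vert A_c^{-\frac12}\sum_eF_e\Big\Vert_p\lesssim_{p,\kappa}\norm{F}_p .
\end{equation}
In particular, $\norm{A_c^{1/2}f}_p\lesssim_{p,\kappa}\norm{\nabla f}_p$.
\end{cor}

\begin{proof}
It suffices to test against $g\geq0$. Put $h=A_c^{-1/2}g$. The function $F_e\nabla_eh$ is invariant under $e$, and $e$ exchanges the sets $\{\nabla_eh>0\}$ and $\{\nabla_eh<0\}$. Hence $\langle F_e,h\rangle=\frac12\langle F_e,\nabla_eh\rangle=\langle F_e,(\nabla_eh)_+\rangle$. Sum over $e$ and use part 1 of Proposition \ref{Prop-obstacle} with $r=p^*$. For the last assertion, take $F_e=c_e\nabla_ef$.
\end{proof}

\section{Gradient estimates for the interchange semigroup}
\label{Sec-gradient}

\subsection{Products of disjoint differences}

In this subsection, we bound in $L^2$ all the differences of higher order at a given scale $R\geq1$. Let $B_R\df\{z\in V:|z|\leq R\}$ and $w_R(z)\df|B_R|^{-1}\e^{-|z|/R}$. Since $|B_R|\approx\min(R,N)^d$, we have $\sum_z|z|^2w_R(z)\lesssim R^2$. We let $Y_{0,R}(u)\df\norm{u}_2^2$ and
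\[
Y_{k,R}(u)\df\sum\ \prod_{j=1}^kw_R(x_j-y_j)\ \norm{\nabla_{x_1y_1}\cdots\nabla_{x_ky_k}u}_2^2,
\]
where the sum runs over the tuples $\xx=(x_1,y_1,\dots,x_k,y_k)$ with distinct entries.

\begin{lemma}
\label{Lem-Y}
For any $k\geq0$, $R\geq1$ and $t>0$, we have $Y_{k,R}(T_tf)\lesssim_k(1+R^2/t)^k\norm{f}_2^2$.
\end{lemma}

\begin{proof}
Define a field of order $2k$ by $\Phi_\xx\df\prod_j\nabla_{x_jy_j}u$ if the entries of $\xx$ are distinct, and $\Phi_\xx\df0$ otherwise. By \eqref{rules}, the map $u\mapsto\Phi$ commutes with $\Sy$, hence with $A$. Let $W(\xx)\df\prod_jw_R(x_j-y_j)^{1/2}$, so that $Y_{k,R}(u)=\norm{W\Phi}_2^2$ and $Y_{k,R}(Au)=\norm{WA\Phi}_2^2$. Keeping only the components $\xx$ which avoid $x$ and $y$, and then using \eqref{path}, we see that
\[
Y_{k+1,R}(u)\leq\sum_{x,y}w_R(x-y)\norm{\nabla_{xy}(W\Phi)}_2^2\lesssim R^2\norm{\nabla(W\Phi)}_2^2 .
\]
For an edge $e$, write $\Phi'=e\Phi$ and $W'(\xx)=W(e\xx)$. We have the pointwise identity
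\[
(W\Phi-W'\Phi')^2=(\Phi-\Phi')(W^2\Phi-W'^2\Phi')+(W-W')^2\Phi\Phi' .
\]
On tuples with distinct entries, $|\log(W/W')|\leq1/R$, so the last term is $\lesssim R^{-2}(W^2\Phi^2+W'^2\Phi'^2)$. It vanishes unless $e$ meets $\xx$, which happens for at most $4dk$ edges. Summing over $e$ and $\xx$ and integrating, we get $\norm{\nabla(W\Phi)}_2^2\leq2\langle WA\Phi,W\Phi\rangle+C_kR^{-2}\norm{W\Phi}_2^2$. Consequently,
\[
Y_{k+1,R}(u)\lesssim_kR^2\,Y_{k,R}(Au)^{\frac12}Y_{k,R}(u)^{\frac12}+Y_{k,R}(u).
\]
Starting from \eqref{spectral}, an induction on $k$ gives $Y_{k,R}(A^jT_tf)\lesssim_{k,j}t^{-2j}(1+R^2/t)^k\norm{f}_2^2$ for all $j\geq0$.
\end{proof}

\subsection{Gradients along random matchings}

A \textit{matching} is a set $M$ of disjoint pairs of points of $V$, which need not be edges. We let $A_M\df\sum_{e\in M}\nabla_e$ and $\nabla_Mu\df(1_{e\in M}\nabla_eu)_e$, a family indexed by all pairs. Let $r_x$ be the distance from $x$ to its partner in $M$, with $r_x=0$ if $x$ has none. Throughout this subsection, $M$ is a random matching such that, for some $\rho\geq1$ and $K\geq1$,
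\begin{equation}
\label{tail}
\Prob(r_x>s\rho)\leq K\e^{-s},\qquad x\in V,\ s\geq0 .
\end{equation}
We fix $t>0$ and put $\Lambda\df1+\rho^2/t$.

\begin{lemma}
\label{Lem-moments}
For any $k\geq1$, we have $\E\langle A_M^kT_tf,T_tf\rangle\lesssim_{k,K}\Lambda^k\norm{f}_2^2$.
\end{lemma}

\begin{proof}
Let $u=T_tf$ and $\nabla_S\df\prod_{e\in S}\nabla_e$ for $S\subseteq M$. The operators $\frac12\nabla_e$, $e\in M$, are commuting projections. Their sum $n$ satisfies $\binom nj=2^{-j}\sum_{|S|=j}\nabla_S$ and $n^k\lesssim_k\sum_{j\leq k}\binom nj$. So it suffices to prove, for every $k$, that
\begin{equation}
\label{goal-S}
\E\sum_{S\subseteq M,\,|S|=k}\norm{\nabla_Su}_2^2\lesssim_{k,K}\Lambda^k\norm{f}_2^2 .
\end{equation}
Let $Z_R(x_1,\dots,x_k)$ be the part of the sum $Y_{k,R}(u)$ with given $x_1,\dots,x_k$. We claim that if $S=\{e_1,\dots,e_k\}$ consists of pairs of length at most $R$, then
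\begin{equation}
\label{spread}
\norm{\nabla_Su}_2^2\lesssim_k\sum_{x_1\in e_1,\dots,x_k\in e_k}Z_R(x_1,\dots,x_k).
\end{equation}
If $|B_R|\leq4k$, this is clear since $w_R\gtrsim_k1$ on $B_R$. Otherwise, let $e_1=\{x,y\}$ and $h=\nabla_{S\setminus\{e_1\}}u$. At least half of the points $z\in x+B_R$ lie outside the $k$ pairs. For each of them, \eqref{path} gives $\norm{\nabla_{xy}h}_2\leq2\norm{\nabla_{xz}h}_2+2\norm{\nabla_{yz}h}_2$, and both $w_R(x-z)$ and $w_R(y-z)$ are $\gtrsim|B_R|^{-1}$. Square and average over $z$. Each resulting term again involves $k$ disjoint pairs, so we can repeat the operation with $e_2,\dots,e_k$. This proves \eqref{spread}.

For each $S$, use \eqref{spread} with $R=2^m\rho$, where $m\geq0$ is the least admissible integer. Given $M$, a tuple $(x_1,\dots,x_k)$ comes from at most one $S$. If $m\geq1$, then $\max_jr_{x_j}>2^{m-1}\rho$. By \eqref{tail}, the left side of \eqref{goal-S} is $\lesssim_{k,K}\sum_{m\geq0}\exp(-2^{m-1})\,Y_{k,2^m\rho}(u)$. Lemma \ref{Lem-Y} completes the proof.
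\end{proof}

The transpositions of $M$ generate a discrete cube, on which a dimension free $L^\infty$ estimate is available. We interpolate it with the preceding moments.

\begin{prop}
\label{Prop-matching}
Suppose $2\leq q<\infty$. We have $(\E\norm{\nabla_MT_tf}_q^q)^{1/q}\lesssim_{q,K}\Lambda^{1/2}\norm{f}_q$.
\end{prop}

\begin{proof}
Let $U_s\df\e^{-sA_M}=\prod_{e\in M}(1-\theta+\theta e)$, where $\theta=\frac12(1-\e^{-2s})$. We use the well-known formula for its gradient, see e.g. \cite{IHV}. Let $\xi_e$ be independent Bernoulli variables of mean $\theta$ and $\gamma_\xi\df\prod_{e\in M}e^{\xi_e}$. Then
\[
\nabla_eU_sh=\frac{1-2\theta}{\theta(1-\theta)}\,\E_\xi\big[(\theta-\xi_e)\gamma_\xi h\big].
\]
Since $(1-2\theta)^2/(\theta(1-\theta))=4/(\e^{4s}-1)\leq1/s$, Bessel's inequality gives $|\nabla_MU_sh|\leq s^{-1/2}\norm{h}_\infty$.

Fix an integer $k\geq q$. Let $s_j\df4^{-j}/\Lambda$ and $\Pi_j\df1-(1-U_{s_j})^k$ for $j\geq0$, and $\Pi_{-1}\df0$. Then $\nabla_MT_t=\sum_{j\geq0}G_j$, where $G_j\df\nabla_M(\Pi_j-\Pi_{j-1})T_t$. We regard $G_j$ as a linear map from functions of $\sigma$ to $\ell^2$-valued functions of $(M,\sigma)$. The operator $\Pi_j$ is the product of $U_{s_j}$ and an operator of norm at most $2^k$ on $L^\infty$. Hence $\norm{G_j}_{\infty\to\infty}\lesssim_k2^j\Lambda^{1/2}$. For $j\geq1$, we have $0\leq\Pi_j-\Pi_{j-1}\leq(s_{j-1}A_M)^k$, so Lemma \ref{Lem-moments} gives
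\[
\E\norm{G_jf}_2^2\leq2s_{j-1}^{2k}\,\E\langle A_M^{2k+1}T_tf,T_tf\rangle\lesssim_{k,K}4^{-2jk}\Lambda\norm{f}_2^2 .
\]
The final bound also holds for $j=0$, since $0\leq\Pi_0\leq1$. By the Riesz-Thorin theorem, $\norm{G_j}_{q\to q}\lesssim_{k,K}2^j4^{-2jk/q}\Lambda^{1/2}\leq8^{-j}\Lambda^{1/2}$, which is summable.
\end{proof}

\subsection{Entropy and the gradient of the semigroup}

Write $T_t=\sum_\gamma\pi_t(\gamma)\gamma$, where $\pi_t$ is a probability on $\Sy$ with full support. It is invariant under inversion and under conjugation by the automorphisms of the graph $V$. If $\gamma$ has law $\pi_t$, then $\gamma(x)-x$ has the law of the position $X_t$ of the simple random walk on $V$ with rate $1$ per edge, started at $0$. The next lemma controls the gradient of a heat kernel by the growth of its entropy, an idea used in \cite{ErK} and \cite{BDKY}. The point here is that the entropy is proportional to the number of edges, up to a logarithm.

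\begin{lemma}
\label{Lem-entropy}
For any $e\in E$ and $t>0$, we have
\[
\sum_\gamma\frac{(\pi_t(\gamma)-\pi_t(e\gamma))^2}{\pi_t(\gamma)+\pi_t(e\gamma)}\lesssim\frac{\log(2+t)}t .
\]
\end{lemma}

\begin{proof}
Since $\frac{(a-b)^2}{a+b}\leq\frac12(a-b)\log\frac ab$, the left side is at most the relative entropy $I(t)\df\sum_\gamma\pi_t(\gamma)\log\frac{\pi_t(\gamma)}{\pi_t(e\gamma)}$. By symmetry, $I(t)$ does not depend on $e$. It is nonincreasing in $t$, because relative entropy decreases when both measures are convolved on the right with $\pi_s$. Let $H(t)$ be the Shannon entropy of $\pi_t$. From $\frac{\mathrm d}{\mathrm dt}\pi_t(\gamma)=\sum_e(\pi_t(e\gamma)-\pi_t(\gamma))$, we get $H'(t)=|E|\,I(t)$. Hence $t|E|\,I(t)\leq H(t)$. A permutation is determined by its values, so $H(t)$ is at most $|V|$ times the entropy of $X_t$. The latter is $\lesssim\log(2+t)$, since $\E|X_t|^2\lesssim t$.
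\end{proof}

\begin{thm}
\label{Th-gradient}
Suppose $2\leq q<\infty$. For any $t>0$, we have
\[
\norm{\nabla T_tf}_q\lesssim_q\sqrt{\frac{\log(2+t)}t}\ \norm{f}_q .
\]
\end{thm}

\begin{proof}
Partition $E$ into at most $3d$ matchings $M_\alpha$. For $t\leq2$, we apply Proposition \ref{Prop-matching} to each of them, with $\rho=1$. It remains to estimate $\nabla T_{2t}f=\nabla T_tu$, where $t\geq1$ and $u=T_tf$. Since $\nabla_ee=-\nabla_e$, we have
\[
\nabla_eT_tu=\frac12\sum_\gamma\big(\pi_t(\gamma)-\pi_t(e\gamma)\big)\nabla_e\gamma u,
\]
and $|\nabla_e\gamma u|$ is unchanged when $\gamma$ is replaced by $e\gamma$. The Cauchy-Schwarz inequality, Lemma \ref{Lem-entropy} and \eqref{rules} give the pointwise bound
\[
|\nabla T_tu|^2\lesssim\frac{\log(2+t)}t\sum_\gamma\pi_t(\gamma)\sum_{e\in E}|\nabla_e\gamma u|^2
=\frac{\log(2+t)}t\sum_\alpha\sum_\gamma\pi_t(\gamma)\,\gamma\big(|\nabla_{\gamma^{-1}M_\alpha}u|^2\big).
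\]
Let $\gamma$ be random with law $\pi_t$. By Jensen's inequality and the invariance of the uniform measure,
\[
\norm{\nabla T_tu}_q\lesssim\sqrt{\frac{\log(2+t)}t}\ \sum_\alpha\big(\E\norm{\nabla_{\gamma^{-1}M_\alpha}T_tf}_q^q\big)^{\frac1q}.
\]
By Proposition \ref{Prop-matching}, it suffices to check \eqref{tail} for $\gamma^{-1}M_\alpha$, with $\rho=\sqrt t$ and $K=K(d)$. We have $r_x\leq\bar r_x\df\max\{|x-y|:\{\gamma x,\gamma y\}\in E\}$, and the law of $\bar r_x$ does not depend on $x$. Therefore
\[
\Prob(\bar r_x>n)\leq\frac2{|V|}\sum_{\{y,y'\}\in E}\Prob\big(|\gamma^{-1}y-\gamma^{-1}y'|>n\big)\leq4d\,\Prob\big(2|X_t|>n-1\big).
\]
We conclude since $\E\exp(2|X_t|/\sqrt t)\lesssim1$ for $t\geq1$.
\end{proof}

\section{An approximate intertwining relation}
\label{Sec-commutation}

In this section, all the estimates are in $L^2$. We fix a direction $i$ and write $\partial=\partial_i$ and $J=J_i$.

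\subsection{Long range derivatives}

For $\phi\colon V\to\R$, we define the field $(D_\phi u)_x\df\sum_z\phi(z)\nabla_{x,x+z}u$. Thus $\partial=D_{\delta_{\ee_i}}$. We first compute the commutator with $A$. The map sending $u$ to the constant family $(u)_x$ commutes with $\Sy$. For the field $(Su)_x\df\sum_y\phi(y-x)(xy)u$, we have $(e\,Su)_x=\sum_y\phi(ey-ex)(xy)\,e\,u$. It follows that
\begin{equation}
\label{commutator}
\big((AD_\phi-D_\phi A)u\big)_x=\sum_{e\in E}\sum_y\big[\phi(ey-ex)-\phi(y-x)\big]\,(xy)\,e\,u .
\end{equation}

This commutator is small when $\phi$ varies slowly. In this subsection and the next, $\ell\geq1$ is an integer and $N\geq30\ell$. We regard $Q\df\{-5\ell,\dots,5\ell\}^d$ as a subset of $V$. We let $D\df D_\phi$, where $\phi$ vanishes outside $Q$ and
\[
\phi(z)\df\frac1{3\ell}\prod_{j=1}^d\frac{(\ell-|z_j-3\ell\delta_{ij}|)_+}{\ell^2},\qquad z\in Q .
\]
On the support of $\phi$, we have $3\leq z_i<4\ell$. Moreover, if $z,z'$ denote neighbours,
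\begin{equation}
\label{phi}
\sum_z\phi(z)=\frac1{3\ell},\qquad\sum_z\phi(z)z=\ee_i,\qquad0\leq\phi\leq\ell^{-d-1},\qquad|\phi(z)-\phi(z')|\leq\ell^{-d-2}.
\end{equation}

\begin{lemma}
\label{Lem-D-commutes}
For any $s>0$, we have $\norm{DT_su-T_sDu}_2\lesssim\ell^{-3/2}\norm{u}_2$.
\end{lemma}

\begin{proof}
We have $DT_s-T_sD=\int_0^sT_{s-r}(AD-DA)T_r\dd r$ and $\int_0^s(r(s-r))^{-1/2}\dd r=\pi$. By \eqref{spectral}, it suffices to show that for any field $\Phi$,
\begin{equation}
\label{form-commutator}
|\langle(AD-DA)u,\Phi\rangle|\lesssim\ell^{-\frac32}\norm{\nabla u}_2\norm{\nabla\Phi}_2 .
\end{equation}
A nonzero term of \eqref{commutator} has $y-x\in Q$ with $(y-x)_i\geq2$, and either $e=\{y,y'\}$ or $e=\{x,x'\}$. In these two cases, we write respectively
\begin{equation}
\label{three-cycles}
(xy)(yy')=(xy')-\nabla_{yy'}(xy'),\qquad(xy)(xx')=(xy)-\nabla_{x'y}(xy).
\end{equation}
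Consider the first terms on the right sides. With $\Delta\phi(z)\df\sum_{|z'-z|=1}(\phi(z')-\phi(z))$, they contribute $-\sum_y\Delta\phi(y-x)(xy)u$ in the first case and $\sum_y\Delta\phi(y-x)(xy)u$ in the second. So they cancel.

To estimate the other terms, put $b(z,z')\df(\sum_x\norm{\nabla_{x+z,x+z'}\Phi_x}_2^2)^{1/2}$ for $z,z'\neq0$. The function $\nabla_{x+z,x+z'}\Phi_x$ is a component of the field $\nabla_{x+z,x+z'}\Phi$. Hence
\begin{equation}
\label{b}
b(z,z')\leq2|z-z'|\,\norm{\nabla\Phi}_2,\qquad\sum_{\{z,z'\}\in E,\ z,z'\neq0}b(z,z')^2\leq\norm{\nabla\Phi}_2^2 .
\end{equation}

In the first case, let $y=x+z$ and $y'=x+z'$. By \eqref{rules}, we have $\langle\nabla_{yy'}(xy')u,\Phi_x\rangle=\frac12\langle(xy')\nabla_{xy}u,\nabla_{yy'}\Phi_x\rangle$. With \eqref{path}, this gives
\begin{equation}
\label{first-kind}
\Big|\sum_x\langle\nabla_{yy'}(xy')u,\Phi_x\rangle\Big|\leq|z|\,\norm{\nabla u}_2\,b(z,z').
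\end{equation}
There are $O(\ell^d)$ pairs $(z,z')$, with coefficients at most $\ell^{-d-2}$. By \eqref{b} and the Cauchy-Schwarz inequality, their total contribution is $\lesssim\ell^{-d-2}\cdot\ell\cdot\ell^{d/2}\norm{\nabla u}_2\norm{\nabla\Phi}_2$, and $\ell^{-1-d/2}\leq\ell^{-3/2}$.

In the second case, let $x'=x+\nn$ and $y=x+z$, where $|\nn|=1$. Since $\nabla_{x'y}(xy)=(xy)\nabla_{xx'}$, we obtain in the same way $|\sum_x\langle\nabla_{x'y}(xy)u,\Phi_x\rangle|\leq\norm{\nabla u}_2\,b(\nn,z)$. Join $\nn$ to $z$ by jumping to $\ee_i$, if $\nn\neq\ee_i$, and then following a geodesic. This path has $O(\ell)$ steps and avoids $0$. So \eqref{path}, \eqref{b} and the Cauchy-Schwarz inequality give $b(\nn,z)\lesssim\ell^{1/2}\norm{\nabla\Phi}_2$. The absolute values of the coefficients have sum $O(\ell^{-2})$, and \eqref{form-commutator} follows.
\end{proof}

\begin{lemma}
\label{Lem-weak}
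For any field $\Phi$, we have $|\langle Du-\partial u,\Phi\rangle|\lesssim\ell\,\norm{\nabla u}_2\norm{\nabla\Phi}_2$.
\end{lemma}

\begin{proof}
Let $\beta(z)\df\sum_x\langle\nabla_{x,x+z}u,\Phi_x\rangle$ and $\omega\df\norm{\nabla u}_2\norm{\nabla\Phi}_2$. Suppose that $|\nn|=1$ and that $z$ and $z+\nn$ are nonzero. Put $y=x+z$ and $y'=y+\nn$. The first identity of \eqref{three-cycles} reads
\[
\nabla_{xy'}-\nabla_{xy}=(xy)\nabla_{yy'}-\nabla_{yy'}(xy').
\]
Moreover $(xy)\Phi_x=\Phi_y-(\nabla_{xy}\Phi)_y$. By \eqref{path}, \eqref{b} and \eqref{first-kind}, we get $|\beta(z+\nn)-\beta(z)-\beta(\nn)|\lesssim|z|\,\omega$. We also have
\[
|\beta(\nn)+\beta(-\nn)|=\Big|\sum_x\big\langle\nabla_{x,x+\nn}u,(\nabla_{x,x+\nn}\Phi)_x\big\rangle\Big|\leq\omega .
\]
Summing along a geodesic, we obtain $|\beta(z)-\sum_jz_j\beta(\ee_j)|\lesssim|z|^2\omega$ for $z\in Q$. Multiply by $\phi(z)$, sum over $z$ and use \eqref{phi}.
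\end{proof}

\subsection{A Bochner identity and a Taylor formula}

The fields $\partial u$ and $Du$ are close only in the weak sense of Lemma \ref{Lem-weak}. In this subsection, we show that $\partial u$ is close to $JDu$ in norm. We fix a function $u$. For $a\in\R[\Sy]$, let $a^x$ be the conjugate of $a$ by the translation by $x$, and let
\[
[a]\df\Big(\sum_{x\in V}\norm{a^xu}_2^2\Big)^{\frac12}.
\]
This is a seminorm. It satisfies $[\gamma a]=[a]$ for $\gamma\in\Sy$, and $[\nabla_e]\leq\norm{\nabla u}_2$ for $e\in E$. We expand $A^2$ into nonnegative local terms, as in the spectral gap arguments of \cite{Kna} and \cite{BCDP}, and then we identify their kernels.

\begin{lemma}
\label{Lem-Bochner}
We have $[a]\lesssim\norm{Au}_2$ in each of the following cases.
\begin{enumerate}
\item $a=\nabla_{e'}\nabla_e$, where $e$ and $e'$ are disjoint edges.
\item $a=\tau\nabla_e-\nabla_{e+\nn}$, where $e\in E$, $|\nn|=1$, and $\tau$ is a permutation supported in $e\cup(e+\nn)$ with $\tau(x)=x+\nn$ for both $x\in e$.
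\item $a=(1-(x'x'')-(xx''))\nabla_{xx'}$, where $x'=x+\ee_j$ and $x''=x+2\ee_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ run over the segments $\{x,x+\ee_j,x+2\ee_j\}$ and $P$ over the unit squares of $V$. Let $A_L$ and $A_P$ be the sums of $\nabla_e$ over the two edges of $L$ and the four edges of $P$. Each edge lies in two segments and $\nabla_e^2=2\nabla_e$. Expanding the square, we obtain
\begin{equation}
\label{Bochner}
A^2=\sum_LA_L(A_L-1)+\sum_PA_P(A_P-2)+\sideset{}{'}\sum_{e,e'}\nabla_{e'}\nabla_e,
\end{equation}
where the last sum runs over the ordered pairs of disjoint edges which are not opposite sides of a square. The eigenvalues of $A_L$ and $A_P$ in the irreducible representations of the permutation groups of $L$ and $P$ are as follows:
\[
\begin{array}{c|ccccc}
&\text{trivial}&\text{standard}&\text{sign}&\text{standard}\otimes\text{sign}&(2,2)\\\hline
A_L&0&1,3&4&&\\
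A_P&0&2,2,4&8&6,6,4&2,6
\end{array}
\]
Indeed, in the standard representations we find the Laplacians of the path and of the $4$-cycle. Their lowest eigenvalues, $1$ and $2$, correspond to the affine functions of mean zero. The representation $(2,2)$ factors through the symmetric group on three letters, with opposite sides having the same image, and $A_P$ acts in it as $2A_L$ does in the standard representation. So all the terms of \eqref{Bochner} are nonnegative operators.

For disjoint edges, $\norm{\nabla_{e'}\nabla_eu}_2^2=4\langle\nabla_{e'}\nabla_eu,u\rangle$. This proves case 1, unless $e'=e+\nn$ is opposite to $e$ in a square. In that situation, we apply \eqref{path} to $\nabla_eu$, along the three other sides of the square spanned by $e+\nn$ and $e+2\nn$.

Let $H_L\df A_L(A_L-1)$ and $H_P\df A_P(A_P-2)+\nabla_{e_1}\nabla_{e_3}+\nabla_{e_2}\nabla_{e_4}$, where $e_1,\dots,e_4$ are the consecutive sides of $P$. By \eqref{Bochner} and case 1, the sum of all the $\langle H_Lu,u\rangle$ and $\langle H_Pu,u\rangle$ is $\lesssim\norm{Au}_2^2$. In the representation $(2,2)$, the two added terms have sum $A_P$, which is invertible. So, in the irreducible representations, the kernels of $H_L$ and $H_P$ contain only constants and affine functions. Suppose that an element $a$ of the group algebra of $L$ or $P$ annihilates the affine functions in the permutation representation. Then $a^*a\leq CH_L$, respectively $a^*a\leq CH_P$, in each irreducible representation, hence in every representation. Therefore $[a]\lesssim_a\norm{Au}_2$.

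Up to translation, cases 2 and 3 concern a bounded number of elements $a$, each supported in a segment or a square. If $g=\sum_yg(y)\delta_y$, then $\nabla_{xx'}g=(g(x')-g(x))(\delta_{x'}-\delta_x)$. It follows at once that $ag=0$ for affine $g$.
\end{proof}

For $\gamma\in\Sy$, we let $|\gamma|\df\sum_y|\gamma(y)-y|$. This length is subadditive and $|\gamma^{-1}|=|\gamma|$. The next lemma says that, to first order, the effect of an exchange depends only on its direction and on the two labels exchanged.

\begin{lemma}
\label{Lem-two-labels}
Let $e=\{x,x+\ee_j\}$ and $e'=\{x',x'+\ee_j\}$. If $\gamma(x)=\gamma'(x')$ and $\gamma(x+\ee_j)=\gamma'(x'+\ee_j)$, then
\[
[\gamma\nabla_e-\gamma'\nabla_{e'}]\lesssim(|\gamma|+|\gamma'|)\,\norm{Au}_2 .
\]
\end{lemma}

\begin{proof}
Suppose first that $x=x'$. The function $n(\zeta)\df[(1-\zeta)\nabla_e]$ is subadditive on $\Sy$. It suffices to show that $n(\zeta)\lesssim|\zeta|\,\norm{Au}_2$ for $\zeta=\gamma'^{-1}\gamma$, which fixes both endpoints of $e$. Write each cycle of $\zeta$ as $(y_1y_2)(y_2y_3)\cdots(y_{k-1}y_k)$. This reduces the problem to a transposition $(yz)$ with $y,z\notin e$. If $d\geq2$, such a transposition is a product of $O(|y-z|)$ edges disjoint from $e$, and we use case 1 of Lemma \ref{Lem-Bochner}. If $d=1$, we also need the transposition $(x-1,x+2)$. Let $e''=\{x+1,x+2\}$ and let $\tau$ be the cycle $x+2\mapsto x+1\mapsto x\mapsto x+2$. Then $\nabla_{x-1,x+2}\,\tau=\tau\nabla_{x-1,x}$, so cases 1 and 2 give
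\[
[\nabla_{x-1,x+2}\nabla_e]\leq2[\nabla_e-\tau\nabla_{e''}]+[\nabla_{x-1,x}\nabla_{e''}]\lesssim\norm{Au}_2 .
\]

In general, $|x-x'|\leq|\gamma|+|\gamma'|$. Apply case 2 along a geodesic from $x$ to $x'$. We get a permutation $\tau$ with $\tau(x)=x'$, $\tau(x+\ee_j)=x'+\ee_j$, $|\tau|\lesssim|x-x'|$ and $[\tau\nabla_e-\nabla_{e'}]\lesssim|x-x'|\,\norm{Au}_2$. The first part of the proof applies to $\gamma$ and $\gamma'\tau$.
\end{proof}

\begin{prop}
\label{Prop-strong}
We have $\norm{\partial u-JDu}_2\lesssim\ell^{-1}\norm{\nabla u}_2+\ell\,\norm{Au}_2$.
\end{prop}

\begin{proof}
In this proof, $\mathcal O(m)$ stands for an element $a\in\R[\Sy]$ with $[a]\lesssim m\norm{Au}_2$. For distinct $y,z\in Q$, choose a product $\gamma$ of at most two transpositions of points of $Q$ with $\gamma(0)=y$ and $\gamma(\ee_j)=z$, and put $\psi_j(y,z)\df\gamma\nabla_{0,\ee_j}$. Since $e\nabla_e=-\nabla_e$, Lemma \ref{Lem-two-labels} gives $\psi_j(z,y)=-\psi_j(y,z)+\mathcal O(\ell)$. Now let $y,z,w\in Q$ be distinct. Multiply the element of case 3 of Lemma \ref{Lem-Bochner}, with $x=0$, on the left by a permutation of length $O(\ell)$ sending $(0,\ee_j,2\ee_j)$ to $(y,z,w)$. By Lemma \ref{Lem-two-labels},
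\[
\psi_j(y,z)=\psi_j(y,w)+\psi_j(w,z)+\mathcal O(\ell).
\]
Put $v_j(y)\df\psi_j(y,0)$ for $y\neq0$ and $v_j(0)\df0$, so that $[v_j(y)]\leq\norm{\nabla u}_2$. The two relations give $\psi_j(y,z)=v_j(y)-v_j(z)+\mathcal O(\ell)$. Hence, for an edge $e=\{x,x+\ee_j\}$ of $Q$ and a permutation $\gamma$ of $Q$ with $|\gamma|\lesssim\ell$,
\begin{equation}
\label{one-step}
\gamma\nabla_e=v_j(\gamma(x))-v_j(\gamma(x+\ee_j))+\mathcal O(\ell)=\Theta(\gamma e)-\Theta(\gamma)+\mathcal O(\ell),
\end{equation}
where $\Theta(\gamma)\df\sum_{x\in Q}\sum_jx_jv_j(\gamma(x))$.

For $y,z\in Q$, write $(yz)=s_1\cdots s_n$ with edges $s_k$ of $Q$ and $n\lesssim\ell$. Then $\nabla_{yz}=\sum_ks_1\cdots s_{k-1}\nabla_{s_k}$. By \eqref{one-step}, this sum telescopes, and we obtain the Taylor formula
\[
\nabla_{yz}=\Theta((yz))-\Theta(1)+\mathcal O(\ell^2)=\sum_j(z_j-y_j)\big(v_j(y)-v_j(z)\big)+\mathcal O(\ell^2).
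\]
For $y\in\{0,\ee_i\}$, let $a_y\df\sum_z\phi(z)\nabla_{y,y+z}$, and put $\phi_j(z)\df z_j\phi(z)$. By \eqref{phi}, we get $a_y=v_i(y)-\sum_{z,j}\phi_j(z)v_j(y+z)+\mathcal O(\ell)$. By \eqref{one-step}, $\nabla_{0,\ee_i}=v_i(0)-v_i(\ee_i)+\mathcal O(\ell)$. Therefore
\[
\nabla_{0,\ee_i}-a_0+a_{\ee_i}=\sum_{z,j}\big(\phi_j(z)-\phi_j(z-\ee_i)\big)v_j(z)+\mathcal O(\ell).
\]
The seminorm of the left side is $\norm{\partial u-JDu}_2$. The sum on the right has $O(\ell^d)$ terms, with coefficients $O(\ell^{-d-1})$.
\end{proof}

\subsection{The intertwining relation}

We return to an arbitrary $N\geq3$. We let $J^{(t)}\df J$ if $t\geq1$ and $J^{(t)}\df\mathrm{Id}$ if $t<1$.

\begin{thm}
\label{Th-commutation}
For any $t>0$ and $t\leq s\leq3t$, we have
\[
\norm{\partial T_sT_tf-J^{(t)}T_s\partial T_tf}_2\lesssim t^{-\frac12}\min\big(t^{\frac12},t^{-\frac1{10}}\big)\norm{f}_2 .
\]
\end{thm}

\begin{proof}
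We may assume that $\norm{f}_2=1$. Let $u=T_tf$.

Suppose $t\geq1$ and let $\ell\df\lceil t^{2/5}\rceil$. If $N<30\ell$, then $t/N^2\gtrsim t^{1/5}$. In this case both terms have norm at most $2\norm{\nabla u}_2$, which is $\lesssim\exp(-ct^{1/5})$ by the spectral gap. If $N\geq30\ell$, we write
\[
\partial T_su-JT_s\partial u=(\partial-JD)T_su+J(DT_s-T_sD)u+JT_s(D-\partial)u .
\]
Apply Proposition \ref{Prop-strong}, Lemma \ref{Lem-D-commutes} and Lemma \ref{Lem-weak} to the three terms, together with \eqref{spectral}. The total is
\[
\lesssim\big(\ell^{-1}t^{-\frac12}+\ell t^{-1}\big)+\ell^{-\frac32}+\ell t^{-1}\lesssim t^{-\frac35}.
\]

Suppose $t<1$. We use \eqref{commutator} with $\phi=\delta_{\ee_i}$. For each $x$, the nonzero terms have $y$ and $e$ within a bounded distance of $x$. For each $e$, the coefficients have sum zero over $y$. So we may replace $(xy)e$ by $(xy)e-1=-(xy)\nabla_e-\nabla_{xy}$. By \eqref{path}, $\norm{(A\partial-\partial A)h}_2\lesssim\norm{\nabla h}_2$ for every $h$. Hence $\norm{\partial T_su-T_s\partial u}_2\lesssim\int_0^s\norm{\nabla T_ru}_2\dd r\lesssim1$.
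\end{proof}

\section{Riesz transforms associated to conservative particle systems}
\label{Sec-Meyer}

\subsection{Meyer's problem for the interchange process}

\begin{thm}
\label{Th-main}
Suppose $2\leq p<\infty$. For any function $f$ on $\Sy$, we have $\norm{\nabla f}_p\approx_p\norm{A^{1/2}f}_p$.
\end{thm}

\begin{proof}
The inequality $\gtrsim$ is in Corollary \ref{Cor-div}. For the other one, it suffices to bound $\partial A^{-1/2}$ on $L^p$ for each direction. Let
\[
\mathcal R_t\df\partial(T_{2t}-T_{3t})T_t-J^{(t)}(T_{2t}-T_{3t})\partial T_t .
\]
By Theorem \ref{Th-commutation}, $\sqrt t\,\norm{\mathcal R_t}_{2\to2}\lesssim\min(t^{1/2},t^{-1/10})$. By Theorem \ref{Th-gradient}, applied to each term, $\sqrt t\,\norm{\mathcal R_t}_{2p\to2p}\lesssim_p\sqrt{\log(2+t)}$. The Riesz-Thorin theorem provides $\theta=\theta(p)>0$ such that
\begin{equation}
\label{remainder}
\sqrt t\,\norm{\mathcal R_t}_{p\to p}\lesssim_p\min(t,t^{-1})^\theta .
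\end{equation}
With $c_0\df\sqrt\pi\,(3^{-1/2}-4^{-1/2})$, we have $c_0A^{-1/2}=\int_0^\infty(T_{2t}-T_{3t})T_t\dd t/\sqrt t$. Hence
\[
c_0\,\partial A^{-\frac12}=\int_0^1(T_{2t}-T_{3t})\partial T_t\,\frac{\mathrm dt}{\sqrt t}+J\int_1^\infty(T_{2t}-T_{3t})\partial T_t\,\frac{\mathrm dt}{\sqrt t}+\int_0^\infty\mathcal R_t\,\frac{\mathrm dt}{\sqrt t}.
\]
The first two terms are bounded by Lemma \ref{Lem-LP}, and the third by \eqref{remainder}.
\end{proof}

\begin{cor}
\label{Cor-small-p}
Suppose $1<p<2$. For any function $f$ on $\Sy$, we have
\[
\norm{A^{\frac12}f}_p\approx_p\inf\big\{\norm{F}_p:\nabla_eF_e=\nabla_ef\text{ for every }e\in E\big\}.
\]
\end{cor}

\begin{proof}
If $F$ is admissible and $h=A^{-1/2}g$, then $\langle A^{1/2}f,g\rangle=\frac12\sum_e\langle\nabla_ef,\nabla_eh\rangle=\sum_e\langle F_e,\nabla_eh\rangle$. So Theorem \ref{Th-main} for $p^*$ gives $\norm{A^{1/2}f}_p\lesssim_p\norm{F}_p$. Conversely, let $h_\pm\df A^{-1/2}(A^{1/2}f)_\pm$ and $F_e\df(\nabla_eh_+)_+-(\nabla_eh_-)_+$. This family is admissible, since $\nabla_e(\nabla_eh)_+=\nabla_eh$ for every $h$. Part 1 of Proposition \ref{Prop-obstacle} gives $\norm{F}_p\lesssim_p\norm{A^{1/2}f}_p$.
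\end{proof}

\begin{remark}
\label{Rem-fail}
The infimum cannot be replaced by $\norm{\nabla f}_p$, for the reason observed by Lamberton on the cube \cite{Lus1}. If $f$ is the indicator of a point, then $\norm{\nabla f}_p\geq|E|^{1/p}\norm{f}_p$. On the other hand, \eqref{sqrt} and $\norm{A}_{p\to p}\leq2|E|$ give $\norm{A^{1/2}f}_p\lesssim|E|^{1/2}\norm{f}_p$. For the exclusion process with $N$ even, the same applies to the indicator of a chessboard configuration.
\end{remark}

\begin{remark}
Symmetric Markov semigroups are analytic on $L^p$ \cite{Ste1}. So Theorem \ref{Th-main} removes the logarithm from Theorem \ref{Th-gradient}: we have $\norm{\nabla T_tf}_p\lesssim_pt^{-1/2}\norm{f}_p$ for $2\leq p<\infty$.
\end{remark}

\subsection{Meyer's problem for exclusion processes}

In this subsection, $\Sigma$ is a finite set, and permutations act on functions of a configuration by $(\gamma f)(\eta)\df f(\eta\circ\gamma)$. A function on $\Sigma^{\Z^d}$ is \textit{local} if it depends on finitely many coordinates.

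\begin{cor}
\label{Cor-exclusion}
Suppose $2\leq p<\infty$. We have $\norm{\nabla f}_{L^p(\nu)}\approx_p\norm{A^{1/2}f}_{L^p(\nu)}$, with the constants of Theorem \ref{Th-main}, in each of the following cases.
\begin{enumerate}
\item $\nu$ is a permutation invariant probability on $\Sigma^V$ and $f$ is arbitrary.
\item $\nu$ is a product of identical probabilities on $\Sigma^{\Z^d}$ and $f$ is local.
\end{enumerate}
In the second case, the domain of $A^{1/2}$ in $L^p(\nu)$ is the completion of the local functions for the norm $\norm{f}_p+\norm{\nabla f}_p$.
\end{cor}

\begin{proof}
1. For fixed $\eta$, the map $f\mapsto f_\eta$, where $f_\eta(\sigma)\df f(\eta\circ\sigma)$, commutes with $\Sy$, hence with each $\nabla_e$ and with $A^{1/2}$. Apply Theorem \ref{Th-main} to $f_\eta$, take $p$-th powers and integrate over $\eta$.

2. Identify $V$ with a box of $\Z^d$ centred near the origin, and denote by $A_N$ the periodic operator. For large $N$, neither $A_Nf$ nor $\norm{\nabla f}_p$ depends on $N$. In particular, $\norm{f-\e^{-tA_N}f}_\infty\lesssim_f\min(t,1)$. By the stirring construction \cite{Lig}, $\e^{-tA_N}f\to\e^{-tA}f$ uniformly for each $t$. Indeed, the finitely many walks started from the support of $f$ reach the boundary before time $t$ with a probability tending to $0$. By \eqref{sqrt} and dominated convergence, $A_N^{1/2}f\to A^{1/2}f$ uniformly, and we pass to the limit in part 1. The last assertion holds because the local functions form a core for $A$ \cite{Lig}, hence for $A^{1/2}$.
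\end{proof}

\subsection{Meyer's problem for dynamics with speed change}

We combine Theorem \ref{Th-main} with the perturbation argument of Meyers \cite{Mrs}.

\begin{thm}
\label{Th-speed}
There exist $\varepsilon(d,\kappa)>0$ and $\delta(d,p)>0$ with the following property. Suppose $2\leq p<\infty$, and that $p\leq2+\varepsilon(d,\kappa)$ or $\kappa\geq1-\delta(d,p)$. For any $\kappa$-elliptic rates $c$ and any function $f$ on $\Sy$, we have
\[
\norm{\nabla f}_p\approx_{p,\kappa}\norm{A_c^{\frac12}f}_p .
\]
\end{thm}

\begin{proof}
The inequality $\gtrsim$ is in Corollary \ref{Cor-div}. Consider the operator
\[
\mathcal K\df A^{-\frac12}(A-A_c)A^{-\frac12}=A^{-\frac12}\sum_e(1-c_e)\nabla_eA^{-\frac12}.
\]
We have $\norm{\mathcal K}_{2\to2}\leq1-\kappa$. By Theorem \ref{Th-main} and \eqref{div} for constant rates, $\norm{\mathcal K}_{q\to q}\lesssim_q1-\kappa$ for $2\leq q<\infty$. Taking $q=p$, we get $\norm{\mathcal K}_{p\to p}\leq\frac12$ if $\kappa\geq1-\delta(d,p)$. Interpolating between $2$ and $q=4$, we get $\norm{\mathcal K}_{p\to p}\leq1-\frac\kappa2$ if $p\leq2+\varepsilon(d,\kappa)$. In both cases, $\norm{(1-\mathcal K)^{-1}}_{p\to p}\leq2/\kappa$. Moreover $(1-\mathcal K)A^{1/2}f=A^{-1/2}A_cf$. The operator $A^{-1/2}A_c^{1/2}$ is bounded on $L^p$ by part 2 of Proposition \ref{Prop-obstacle} and duality. We conclude that
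\[
\norm{\nabla f}_p\lesssim_p\norm{A^{\frac12}f}_p\lesssim_\kappa\norm{A^{-\frac12}A_cf}_p\lesssim_p\norm{A_c^{\frac12}f}_p .\qedhere
\]
\end{proof}

\begin{remark}
As in part 1 of Corollary \ref{Cor-exclusion}, Theorem \ref{Th-speed} passes to exclusion processes on $V$ with rates $c_e(\eta)=c_e(\eta\circ e)\in[\kappa,1]$. This includes the nongradient models which are reversible for the Bernoulli measures. Three cases of Funaki's question are not settled here: speed change when both $p$ and $1/\kappa$ are large, dynamics which are reversible for interacting Gibbs measures, and boxes with reflecting boundary. Translation invariance is used in Lemma \ref{Lem-entropy} and throughout Section \ref{Sec-commutation}.
\end{remark}

\begin{thebibliography}{BDKY}
\small

\bibitem[ArK]{ArK} C. Arhancet and C. Kriegler. Riesz transforms, Hodge-Dirac operators and functional calculus for multipliers. Lecture Notes in Math. 2304, Springer, 2022.

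\bibitem[BaR]{BaR} N. Badr and E. Russ. Interpolation of Sobolev spaces, Littlewood-Paley inequalities and Riesz transforms on graphs. Publ. Mat. 53 (2009).

\bibitem[Bak]{Bak} D. Bakry. \'Etude des transformations de Riesz dans les vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee. S\'eminaire de Probabilit\'es XXI, Lecture Notes in Math. 1247, Springer, 1987.

\bibitem[BDKY]{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin. Disorder, entropy and harmonic functions. Ann. Probab. 43 (2015).

\bibitem[BCDP]{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. J. Funct. Anal. 232 (2006).

\bibitem[CLR]{CLR} P. Caputo, T. M. Liggett and T. Richthammer. Proof of Aldous' spectral gap conjecture. J. Amer. Math. Soc. 23 (2010).

\bibitem[CCH]{CCH} L. Chen, T. Coulhon and B. Hua. Riesz transforms for bounded Laplacians on graphs. Math. Z. 294 (2020).

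\bibitem[CDLY]{CDLY} P. Chen, X. T. Duong, J. Li and L. Yan. Riesz transforms on complete Riemannian manifolds for $p>2$. Preprint, arXiv:2611.35488.

\bibitem[CJLL]{CJLL} R. Chen, R. Jiang, B. Li and H.-Q. Li. The Coulhon-Duong conjecture for the Riesz transform on complete Riemannian manifolds. Preprint, arXiv:2609.23503.

\bibitem[DSC]{DSC} P. Diaconis and L. Saloff-Coste. Comparison techniques for random walk on finite groups. Ann. Probab. 21 (1993).

\bibitem[DIPV]{DIPV} K. Domelevo, P. Ivanisvili, S. Petermichl and A. Volberg. Dimension-free bounds for Riesz transforms on the Hamming cube via a Bellman function. Preprint, arXiv:2606.20289.

\bibitem[ErK]{ErK} A. Erschler and A. Karlsson. Homomorphisms to $\R$ constructed from random walks. Ann. Inst. Fourier 60 (2010).

\bibitem[Fun]{Fun} T. Funaki. $L^p$-Boltzmann-Gibbs principle via Littlewood-Paley-Stein inequality. Preprint, arXiv:2512.05687.

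\bibitem[IHV]{IHV} P. Ivanisvili, R. van Handel and A. Volberg. Rademacher type and Enflo type coincide. Ann. of Math. 192 (2020).

\bibitem[JMP]{JMP} M. Junge, T. Mei and J. Parcet. Noncommutative Riesz transforms -- dimension free bounds and Fourier multipliers. J. Eur. Math. Soc. 20 (2018).

\bibitem[KiL]{KiL} C. Kipnis and C. Landim. Scaling limits of interacting particle systems. Springer, 1999.

\bibitem[Kna]{Kna} S. Knabe. Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. J. Statist. Phys. 52 (1988).

\bibitem[Lig]{Lig} T. M. Liggett. Interacting particle systems. Springer, 1985.

\bibitem[Lus1]{Lus1} F. Lust-Piquard. Riesz transforms associated with the number operator on the Walsh system and the fermions. J. Funct. Anal. 155 (1998).

\bibitem[Lus2]{Lus2} F. Lust-Piquard. Dimension free estimates for discrete Riesz transforms on products of abelian groups. Adv. Math. 185 (2004).

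\bibitem[Mey1]{Mey1} P.-A. Meyer. D\'emonstration probabiliste de certaines in\'egalit\'es de Littlewood-Paley. S\'eminaire de Probabilit\'es X, Lecture Notes in Math. 511, Springer, 1976.

\bibitem[Mey2]{Mey2} P.-A. Meyer. Transformations de Riesz pour les lois gaussiennes. S\'eminaire de Probabilit\'es XVIII, Lecture Notes in Math. 1059, Springer, 1984.

\bibitem[Mrs]{Mrs} N. G. Meyers. An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations. Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem[OSS]{OSS} Y. Ouyang, D. Spector and C. B. Stockdale. A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$. Preprint, arXiv:2608.18068.

\bibitem[Pis]{Pis} G. Pisier. Riesz transforms: a simpler analytic proof of P.-A. Meyer's inequality. S\'eminaire de Probabilit\'es XXII, Lecture Notes in Math. 1321, Springer, 1988.

\bibitem[Ste1]{Ste1} E. M. Stein. Topics in harmonic analysis related to the Littlewood-Paley theory. Ann. of Math. Studies 63, Princeton University Press, 1970.

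\bibitem[Ste2]{Ste2} E. M. Stein. Some results in harmonic analysis in $\R^n$, for $n\to\infty$. Bull. Amer. Math. Soc. 9 (1983).

\bibitem[Wan]{Wan} Z. Wang. Endpoint Riesz transforms on normalized graphs. Preprint, arXiv:2609.28531.

\end{thebibliography}

\end{document}
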